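# The Hard Phase of Rank-One Matrix Estimation Requires Quadratic Communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** A vector $x$ with $n$ independent entries is observed through noisy, possibly non-linear, entrywise measurements of $xx^T$. The global minimum of the Bethe mutual information gives the best achievable accuracy. Efficient algorithms are believed to stop at its first local minimum, as approximate message passing (AMP) does. We prove this unconditionally for algorithms limited in communication or memory. Let the measurements be divided arbitrarily among players, each holding a small enough constant fraction and having unlimited computing power. Any protocol that improves on the first local minimum then exchanges $\Omega(n^2)$ bits, whatever the number of rounds, while AMP needs only $n\,\mathrm{polylog}\,n$ bits. The result holds for every finitely supported prior and every regular channel. The same limit applies to streaming algorithms whose passes times memory is $o(n^2)$, and to algorithms making $o(n/\log n)$ matrix–vector products at polynomial precision. For sparse PCA, the cost of weak recovery jumps from nearly linear to at least quadratic exactly at the spectral threshold.

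## I. Introduction and main results

Sparse PCA, submatrix localization and community detection in dense graphs are instances of one estimation problem. A vector $x\in\mathbb R^n$ has i.i.d. entries drawn from a prior $p$ with finite support. Independently for $i\le j$, we observe

$$Y_{ij}\sim P_{\rm out}(\cdot\,|\,W_{ij}),\qquad W=xx^T/\sqrt n. \tag{1}$$

The prior and the channel are known and do not depend on $n$. We call the channel *regular* if, for small $w$, it has a density $\ell_w$ with respect to $P_0=P_{\rm out}(\cdot|0)$, and there is a score function $S$ with

$$\|\ell_w-1-wS\|_{L^2(P_0)}=O(w^2),\qquad \mathbb E_{P_0}S^6<\infty,\qquad \frac1\Delta:=\mathbb E_{P_0}S^2>0. \tag{2}$$

Gaussian noise of variance $\Delta$ is regular. So is any smooth channel with finitely many outputs, positive probabilities and non-zero Fisher information.

Let $X\sim p$ and $Z\sim\mathcal N(0,1)$ be independent, and set

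$$\rho=\mathbb EX^2,\qquad i_0(\gamma)=I(X;\sqrt\gamma X+Z),\qquad \Psi(\gamma)=\mathbb E\big[\mathbb E[X\,|\,\sqrt\gamma X+Z]^2\big].$$

Krzakala, Xu and Zdeborová [1] showed that, under similar assumptions, the mutual information per variable asymptotically depends on the channel only through $\Delta$. They bounded it above by the Bethe mutual information

$$i_{\rm B}(m)=\frac{(\rho-m)^2}{4\Delta}+i_0(m/\Delta),\qquad\text{for which}\qquad i_{\rm B}'(m)=\frac{m-\Psi(m/\Delta)}{2\Delta}. \tag{3}$$

Their bound is tight [2, 3]. For Gaussian noise, if $i_{\rm B}$ has a unique global minimizer $m_{\rm IT}$, the minimum mean squared error on $xx^T$ is $(\rho^2-m_{\rm IT}^2+o(1))n^2$. Message passing instead stops at the first local minimum,

$$m_{\rm Algo}=\inf\{m\ge0:\ \Psi(m/\Delta)<m\}. \tag{4}$$

The region $m_{\rm Algo}<m_{\rm IT}$ is called the *hard phase*. It appears in [1] for sparse PCA, and no efficient algorithm is expected to improve on $m_{\rm Algo}$ there [4]. A proof for all polynomial-time algorithms is beyond current complexity theory, so the known sharp results restrict the form of the estimator. We restrict only the amount of information that moves between different parts of the data.

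### A. Main results

In a *protocol*, the entries of $Y$ are partitioned among any number of players, in a way that does not depend on the data. The players write bits on a public board. The board determines who writes next, and each bit is an arbitrary function of the board and of the writer's entries. Public and private coins are allowed. The cost $B$ is the maximal number of bits written. The estimator $\hat x$ is a function of the board and the public coins. Its accuracy is the overlap

$$\mathrm{ov}(\hat x)=\frac{\langle x,\hat x\rangle^2}{n|\hat x|^2},\qquad \mathrm{ov}(0)=0.$$

**Theorem 1 (Communication lower bound).** *Assume model (1) with a regular channel. For every $m>m_{\rm Algo}$ there is $\eta>0$ with the following property. For any sequence of protocols in which each player holds at most $\eta n^2$ entries and $B=o(n^2)$,*

$$\mathbb P\big(\mathrm{ov}(\hat x)\ge m\big)\to0 .$$

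Equivalently, reaching overlap $m$ with any fixed positive probability costs $\Omega(n^2)$ bits. Some limit on each share is necessary, since a player who holds everything can compute the Bayes estimator alone.

Both the threshold and the order $n^2$ are optimal. For Gaussian noise and all $\Delta$ outside a countable set, AMP reaches any overlap below $m_{\rm Algo}$, using a spectral initialization when the prior is centred [5, 6]. This takes $O(\log n)$ matrix–vector products, hence $n\,\mathrm{polylog}\,n$ bits for a fixed number of players. On the other side, for a finite output alphabet the whole input has $O(n^2)$ bits.

We write w.h.p. for "with probability tending to one".

**Corollary 2 (Mean squared error).** *In the setting of Theorem 1, after decreasing $\eta$, any matrix $\hat M$ computed from the board satisfies $\|xx^T-\hat M\|_F^2\ge(\rho^2-m^2)n^2$ w.h.p.*

**Corollary 3 (Streaming).** *Suppose an algorithm reads the entries $Y_{ij}$, $i\le j$, in any fixed order. It makes $P$ passes, keeps at most $M$ bits from one entry to the next, and computes $\hat x$ from its final memory. If $PM=o(n^2)$, then $\mathrm{ov}(\hat x)<m$ w.h.p. for every $m>m_{\rm Algo}$.*

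**Corollary 4 (Queries).** *Fix $C$. Suppose an algorithm adaptively chooses functions $\varphi_{ij}$ bounded by $n^C$, and receives $\sum_{i\le j}\varphi_{ij}(Y_{ij})$ plus a fresh standard Gaussian. If it makes $o(n^2/\log n)$ queries, then $\mathrm{ov}(\hat x)<m$ w.h.p. for every $m>m_{\rm Algo}$.*

After rescaling, a query returns an additive statistic to any inverse-polynomial precision. A matrix–vector product costs $n$ queries. Corollary 4 therefore covers $o(n/\log n)$ iterations of any first-order method run at this precision, with arbitrary computation between iterations.

### B. Relation to previous works

AMP is optimal among first-order methods with a bounded number of iterations [7, 8]. It is also optimal among polynomial estimators of bounded degree [9], of degree $o(n^{1/60})$ [10], and, under a stability condition, of degree $o(n)$ [11]. Protocols are a different kind of class. Their players may run exhaustive searches on a constant fraction of the data, and no algebraic or smoothness restriction is placed on their messages.

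Logarithmic lower bounds on matrix–vector queries for spiked matrices were proved in [12]. Communication and memory lower bounds for statistical problems, including planted clique and tensor PCA, appear in [13, 14, 15]. These works determine orders of magnitude. To our knowledge, Theorem 1 is the first communication lower bound that identifies the AMP threshold and the AMP error exactly.

The proof has two parts.

1. A cavity argument shows that, if the players know the signal up to overlap $\theta$, their messages reveal no more about a single coordinate than a scalar Gaussian channel with signal-to-noise ratio close to $\theta/\Delta$.
2. A monitor stops the protocol when a player's knowledge first reaches a level $\theta$ with $\Psi(\theta/\Delta)<\theta$. At that moment the first part gives a contradiction.

Several ingredients are borrowed. We use the product structure of protocols [16], the area theorem for erasures [17], Marton's transport inequality [18], covariance bounds from Gaussian side information [19], and the pathwise relation between information and estimation error [20]. The noisy stopping rule adapts the sparse vector technique of differential privacy [21]. The two-replica treatment of the cavity field follows [22]. Excluding intermediate values of a slowly moving quantity is the logic of the overlap gap method [23].

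Our theorem is not a superpolynomial lower bound on running time, because a polynomial-time algorithm may store the whole matrix. We also do not determine the largest admissible $\eta$. Extensions to higher rank and to rectangular matrices are natural next questions.

## II. Application to sparse Rademacher variables

Let $X$ equal $\pm1$ with probability $\rho/2$ each, and $0$ otherwise, and take Gaussian noise. Since $\Psi(\gamma)=\rho^2\gamma+o(\gamma)$, we have $m_{\rm Algo}=0$ for $\Delta>\rho^2$. For $\Delta<\rho^2$ the top eigenvector has positive overlap. The spectral threshold is thus $\Delta_{\rm Algo}=\rho^2$; the value $\sqrt\rho$ in [1] appears to be a misprint.

Let $H(p)$ be the entropy of the prior in nats. By (3), $i_{\rm B}(0)=\rho^2/(4\Delta)$ and $i_{\rm B}(\rho)\le H(p)$. Hence zero is not a global minimizer when $\Delta<\rho^2/(4H(p))$, and non-trivial estimation is then possible [2, 3]. We obtain the following picture.

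1. If $\Delta<\rho^2$, positive overlap is reached with $n\,\mathrm{polylog}\,n$ bits.
2. If $\rho^2<\Delta<\rho^2/(4H(p))$, positive overlap is possible, but reaching any fixed $m>0$ costs $\Omega(n^2)$ bits once the shares are small enough.

For $\rho=0.05$, one of the densities plotted in [1], $H(p)\approx0.233$, so the second regime contains $\rho^2<\Delta<1.07\rho^2$. The ratio of its endpoints diverges as $\rho\to0$.

The lower bound also applies to the random graph with edge probabilities $\frac12+W_{ij}/(2\sqrt\Delta)$. There, for $\Delta>\rho^2$, the players must exchange a constant fraction of the number of bits in the adjacency matrix.

## III. Channel universality and the cavity law

We first fix the parameters. Put $\lambda=1/\Delta$ and $b=\max\{|a|:p(a)>0\}$. If $m>\rho$, the theorem follows from Cauchy–Schwarz and the law of large numbers. Otherwise (4) provides $\theta<m$ with $\Psi(\lambda\theta)<\theta$. In particular $(\mathbb EX)^2<\theta<\rho$.

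Choose small $\eta,\zeta,\varepsilon>0$, with $\eta^{1/3}\le1/4$, and set $\bar\gamma=\lambda\theta+2\lambda b^2(\zeta+\eta^{1/3})$. We require

$$\rho-m<(1-\zeta)(\rho-\theta),\qquad \frac{2i_0(\varepsilon)}{\varepsilon}>\rho-\theta,\qquad \rho-\Psi(\bar\gamma)-C_1\sqrt\varepsilon>\frac{\rho-\theta}{1-2\eta^{1/3}}. \tag{5}$$

Here $C_1$ depends only on $p$ and is fixed in Section V-D. This choice is possible because $\Psi$ is continuous and $2i_0(\varepsilon)/\varepsilon\to\operatorname{Var}X$ as $\varepsilon\to0$.

We prove the theorem for shares of size at most $\eta n^2/2$. Merging players, we may assume that there is a fixed number $k$ of them, holding sets $E_1,\dots,E_k$ of at most $\eta n^2$ entries each. Suppose, for a contradiction, that along a subsequence the success probability stays bounded away from zero. Implicit constants may depend on all the fixed parameters. We write $|v|_T^2=\sum_{r\in T}v_r^2$.

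### A. Linearizing the channel

Let $S_n$ be $S\mathbf 1\{|S|\le n^{1/4}\}$ minus its mean. By (2), $\mathbb E_{P_0}S=0$ and $\|S-S_n\|_{L^2}^2=O(1/n)$. For $w=O(n^{-1/2})$, the $\chi^2$-divergence of $P_{\rm out}(\cdot|w)$ from $(1+wS_n)P_0$ is therefore $O(n^{-2})$. Its divergence from $P_0$ is $O(1/n)$.

Consider the model with law $(1+W_eS_n)P_0$ for off-diagonal entries $e$ and law $P_0$ on the diagonal. Model (1) has bounded $\chi^2$-divergence from it. The success probability thus stays bounded away from zero in the new model, and we work there from now on.

By averaging, we fix the diagonal entries and all coins. The protocol is then deterministic, and we pad it to write exactly $B$ bits. Henceforth $E_j$ contains only off-diagonal pairs, and

$$N_j(i)=\{r:\{i,r\}\in E_j\}.$$

### B. Blank entries

Choose $\delta=\delta_n\to0$ with $B=o(\delta n^2)$. Add a blank symbol $*$ to the output alphabet, and define

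$$\tilde P=(1-\delta)P_0+\delta\,\mathbf 1_*,\qquad \tilde S=\frac{S_n}{1-\delta},\qquad \tilde S(*)=0.$$

Draw $\tilde Y_e$ from $(1+W_e\tilde S)\tilde P$. Filling every blank with an independent sample from $P_0$ produces exactly the law of $Y$. We generate $Y$ in this way.

Write $S_e=\tilde S(\tilde Y_e)$. Under $\tilde P$ it is centred, has variance $\lambda+o(1)$ and bounded fourth moment, and is $O(n^{1/4})$. By Taylor expansion, uniformly over vectors $v$ with bounded entries,

$$\mathbb E_{g\sim\tilde P^{\otimes}}\,e^{\langle\tilde S(g),v\rangle/\sqrt n}=e^{\lambda|v|^2/(2n)+o(1)}. \tag{6}$$

The event that the board starts with a string $\pi$ is an intersection of $k$ events, one for each player. Averaging over the blanks gives functions $f_j^\pi\in[0,1]$ with

$$\mathbb P(\text{the board starts with }\pi\mid x,\tilde Y)=\prod_{j=1}^kf_j^\pi(\tilde Y_{E_j}). \tag{7}$$

### C. Removing the signal from one row

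Let $L$ be an independent uniform index in $[n]$, and let $\mathbb P$ be the law just constructed. The *cavity law* $\mathbb Q$ is the same, except that the entries of $\tilde Y$ in row $L$ are drawn from $\tilde P$. The protocol is unchanged. With

$$R_a=\prod_{r\ne L}\Big(1+\frac{a\,x_rS_{Lr}}{\sqrt n}\Big),\qquad\text{we have}\qquad \frac{d\mathbb P}{d\mathbb Q}=R_{x_L}. \tag{8}$$

For fixed real $a$, we have $|\log R_a|=O(n^{3/4})$. Each fixed real power of one factor has $\tilde P$-mean $1+O(1/n)$, so $R_a$ and $1/R_a$ have bounded moments of all orders. In particular, an event holds w.h.p. under $\mathbb P$ if and only if it does under $\mathbb Q$.

The bound on $B$ enters through the next lemma, proved in Appendix A. Let $\bar d$ denote the smallest expected Hamming distance in a coupling of two laws.

**Lemma 5.** *Let $\nu$ be the conditional law under $\mathbb Q$ of row $L$ of $\tilde Y$, given $L$, the other entries of $\tilde Y$ and the final board. Then $\mathbb E_{\mathbb Q}\,\bar d(\nu,\tilde P^{\otimes})=o(n)$.*

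The blanks are needed here. Without them, a short hash on the board could determine any row from the other rows.

## IV. Monitoring the protocol

### A. Measuring what a player knows

We let the players receive their data gradually. For $0\le t\le n$, let $\mathcal F_t^j$ consist of the entries of $\tilde Y_{E_j}$ with both indices at most $t$; the board is empty at these times. For $n<t\le n+B$, let $\mathcal F^j_t$ consist of $\tilde Y_{E_j}$ and the first $t-n$ bits $\pi$. By (7), the posterior under $\mathbb P$ is

$$\mu_t^j(x')\propto p^{\otimes n}(x')\prod_{\substack{\{i,r\}\in E_j\\ i,r\le t}}\Big(1+\frac{x_i'x_r'S_{ir}}{\sqrt n}\Big)\prod_{j'\ne j}\mathbb E\big[f_{j'}^\pi(\tilde Y_{E_{j'}})\,\big|\,x=x'\big]. \tag{9}$$

The player's own factor $f_j^\pi$ cancels in the normalization.

A *test* is a pair $\alpha=(i,j)$ such that $T_\alpha:=N_j(i)$ has at least $\zeta n/k$ elements. Each test has its own side channel, which the protocol does not see:

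$$y_r^\alpha(s)=sx_r+Z_r^\alpha(s),\qquad r\in T_\alpha,\quad 0\le s\le\varepsilon.$$

The $Z_r^\alpha$ are independent Brownian motions. Define the *loss* of the test at time $t$ by

$$K_t^\alpha=\frac2\varepsilon\log\frac{\Lambda_\alpha(x)}{\mu_t^j(\Lambda_\alpha)},\qquad \Lambda_\alpha(v)=\exp\sum_{r\in T_\alpha}\Big(v_ry_r^\alpha(\varepsilon)-\frac\varepsilon2v_r^2\Big).$$

Associated with it is the estimator

$$v^{t,\alpha}=\frac1\varepsilon\int_0^\varepsilon\mathbb E_{\mathbb P}\big[x\,\big|\,\mathcal F_t^j,\,y^\alpha(s)\big]\,ds.$$

We also introduce one more independent channel, $y'=\sqrt\sigma\,x+z$, with $z$ standard Gaussian. The sequence $\sigma=o(1)$ is chosen in Section V-A.

The next lemma, proved in Appendix B, says that the loss behaves like the player's squared error on $T_\alpha$ and cannot drop suddenly.

**Lemma 6.** *The following hold under $\mathbb P$.*

*(a) W.h.p., $|x-v^{t,\alpha}|^2_{T_\alpha}\le K_t^\alpha+o(n)$ for all $t$ and $\alpha$.*

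*(b) Fix $t$, tests $\alpha=(i,j)$ and $\beta\neq\alpha$, and a function $u\in[-b,b]^n$ of $(\mathcal F_t^j,y',y^\beta)$. With probability $1-O(e^{-c\sqrt n})$,*

$$K_t^\alpha\le|x-u|_{T_\alpha}^2+b^2|T_\beta|+o(n).$$

*The error terms are uniform in these choices. The term $b^2|T_\beta|$ can be dropped if $u$ does not use $y^\beta$.*

*(c) W.h.p., $K_0^\alpha>(\rho-\theta)|T_\alpha|$ and $K_{t+1}^\alpha\ge K_t^\alpha-O(n^{3/4})$ for all $t$ and $\alpha$.*

### B. The stopping rule

The monitor goes through the pairs $(t,\alpha)$ in a fixed order with $t$ non-decreasing. At each pair it uses a fresh uniform variable to stop with probability

$$\min\Big\{1,\ \exp\Big(n^{-7/8}\big[(\rho-\theta)|T_\alpha|-K_t^\alpha\big]\Big)\Big\}.$$

Let $A$ be the event that it stops, and $(\tau,\alpha^*)$ the pair at which it does. On $A^c$, set $(\tau,\alpha^*)=(n+B,\emptyset)$.

The *cavity monitor* uses the same uniform variables and the same board. It computes the losses with coordinate $L$ omitted from every $\Lambda_\alpha$, and with the factors of row $L$ omitted from the first product in (9). Let $(\tau^\circ,\alpha^\circ)$ be its outcome.

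**Lemma 7.** *The following hold w.h.p.*

*(a) If $\mathrm{ov}(\hat x)\ge m$, then $A$ occurs.*

*(b) On $A$, we have $|x-v^{\tau,\alpha^*}|^2_{T_{\alpha^*}}\le(\rho-\theta)|T_{\alpha^*}|+o(n)$.*

*(c) Every test satisfies $K_\tau^\alpha\ge(\rho-\theta)|T_\alpha|-o(n)$.*

*(d) $(\tau^\circ,\alpha^\circ)=(\tau,\alpha^*)$.*

*Proof.* (a) Normalize $|\hat x|^2=n$. If $\mathrm{ov}(\hat x)\ge m$, one of the two vectors $u=\pm\sqrt m\,\hat x$ satisfies $|x-u|^2\le|x|^2-mn$. This remains true after clipping $u$ to $[-b,b]^n$.

The sets $N_j(1)$ are disjoint, and those belonging to tests cover at least $(1-\zeta)n-1$ indices. If the monitor never stops, all final losses exceed their thresholds. Lemma 6(b) then gives $|x-u|^2\ge(1-\zeta)(\rho-\theta)n-o(n)$. Since $|x|^2=\rho n+o(n)$ w.h.p., this contradicts (5).

(b) There are $O(n^3)$ pairs. The probability of stopping at a pair whose loss exceeds its threshold by $n^{9/10}$ is thus $O(n^3e^{-n^{1/40}})$. Now apply Lemma 6(a).

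(c) Before time $\tau$, every loss is above its threshold. Apply Lemma 6(c).

(d) Omitting row $L$ changes the density (9) by a factor $e^{O(n^{3/4})}$. Omitting coordinate $L$ changes $\Lambda_\alpha$ by a factor $e^{O(1+|y_L^\alpha(\varepsilon)|)}$. So w.h.p. all the stopping probabilities of the two monitors agree up to a factor $1+O(n^{-1/8})$.

Condition on such data. The probability that the monitors first disagree at a given pair is at most $O(n^{-1/8})$ times the probability that the first monitor stops there. Summing over the pairs gives $O(n^{-1/8})$. ∎

By (a), we may pass to a subsequence along which $\mathbb P(A)\to p_*>0$.

## V. Proving the lower bound

### A. The players' estimates in the cavity

Write $N_j=N_j(L)$, and let $g_j=(\tilde Y_{Lr})_{r\in N_j}$ be player $j$'s part of row $L$. Let $\pi$ be the board at time $\tau^\circ$. The *cavity data* $\mathcal C$ consist of:

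- $L$ and $(\tau^\circ,\alpha^\circ,\pi)$;
- the entries of $\tilde Y$ outside row $L$;
- all coordinates other than $L$ of $x$, of $y'$ and of the paths $y^\alpha$.

The cavity monitor sees row $L$ only through the board, and does not see $x_L$. Hence (7) gives the following key property.

**(CI)** Under $\mathbb Q$ and given $\mathcal C$, the variables $x_L,g_1,\dots,g_k$ are independent. Moreover $x_L\sim p$, and $g_j$ has law $\nu_j(dg)\propto f_j^\pi(g,\tilde Y_{E_j\setminus\text{row }L})\,\tilde P^\otimes(dg)$.

The *view* $\mathcal V_j$ of player $j$ is the part of $\mathcal C$ made of $L$, $(\tau^\circ,\alpha^\circ)$, $\mathcal F_{\tau^\circ}^j$ without row $L$, and $y'_{-L}$. If $\alpha^\circ=(i,j)$ for some $i$, the view also contains $y^{\alpha^\circ}_{-L}$. Let $\mathcal V_j^0$ be the view without $y'_{-L}$.

The law $\nu_j$ is a function of $\mathcal V_j^0$; for $\tau^\circ\le n$ it is simply $\tilde P^\otimes$. By (CI), $g_j$ is therefore independent of $(\mathcal C,g_{-j})$ given $\mathcal V_j$. Define

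$$u_j=\mathbb E_{\mathbb Q}[x_{-L}\mid\mathcal V_j],\qquad w_j=(x-u_j)\mathbf 1_{N_j}.$$

The law $\bigotimes_j\nu_j$ is the conditional average, given $\mathcal C$, of the law $\nu$ in Lemma 5. Since $\bar d$ is convex, $\mathbb E_{\mathbb Q}\bar d(\nu_j,\tilde P^\otimes)=o(n)$. Using an optimal coupling that depends only on $\nu_j$, draw $g_j'$ from $g_j$ so that $g_j'\sim\tilde P^\otimes$ given $\mathcal C$.

Unconditionally, both $g_j$ and $g_j'$ have i.i.d. entries of law $\tilde P$. Cauchy–Schwarz and the fourth moment bound then give

$$\mathbb E_{\mathbb Q}|c_j|^2=o(n),\qquad c_j:=\tilde S(g_j)-\tilde S(g_j'). \tag{10}$$

This construction does not involve $y'$.

**Lemma 8.** *One can choose $\sigma=o(1)$ so that, for every $j$, the three quantities*

$$\frac{\langle w_j,\tilde w_j\rangle}{n},\qquad \frac{\langle u_j,w_j\rangle}{n},\qquad \frac{\langle c_j,w_j\rangle}{\sqrt n}$$

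*tend to zero in $\mathbb Q$-probability. Here $\tilde w_j$ is an independent copy of $w_j$ given $\mathcal V_j$.*

*Proof.* By (10), there is $\sigma_0\to0$ with $n\sigma_0\to\infty$ and $\mathbb E|c_j|^2=o(n\sigma_0)$ for all $j$. Let $\Sigma_j$ be the covariance of $x_{-L}$ given $\mathcal V_j$. The standard identity for a Gaussian channel is

$$\frac{d}{d\sigma}\mathbb E|u_j|^2=\mathbb E\operatorname{tr}\Sigma_j^2.$$

Since $|u_j|^2\le b^2n$, some $\sigma\in[\sigma_0,2\sigma_0]$ satisfies $\sum_j\mathbb E\operatorname{tr}\Sigma_j^2\le kb^2n/\sigma_0=o(n^2)$. The first two claims follow from

$$\mathbb E\langle w_j,\tilde w_j\rangle^2\le\mathbb E\operatorname{tr}\Sigma_j^2,\qquad \mathbb E\langle u_j,w_j\rangle^2\le b^2n\,(\mathbb E\operatorname{tr}\Sigma_j^2)^{1/2}.$$

Given $\mathcal V_j^0$, the vector $c_j$ is independent of $(x_{-L},y'_{-L})$. Thus $\langle c_j,u_j\rangle$ is the best estimator of $\langle c_j,x\rangle$ from $(\mathcal V_j,c_j)$. Comparing it with $\langle c_j,y'\rangle/\sqrt\sigma$ gives

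$$\mathbb E\langle c_j,w_j\rangle^2\le\mathbb E|c_j|^2/\sigma=o(n).\qquad∎$$

### B. The effective signal-to-noise ratio

Define the cavity field and its strength by

$$h=\sum_jh_j,\quad h_j=\frac1{\sqrt n}\sum_{r\in N_j}S_{Lr}\,u_{j,r},\qquad\gamma=\sum_j\gamma_j,\quad\gamma_j=\frac\lambda n|u_j|_{N_j}^2.$$

The player who triggers the stop has extra side information. To control its effect, we discard a few indices from each test $\alpha=(i,j)$:

$$T_\alpha'=\big\{l\in T_\alpha:\ \min(|N_j(i)|,|N_j(l)|)\le\eta^{1/3}n\big\}.$$

At most $2\eta^{2/3}n$ indices $l$ have $|N_j(l)|>\eta^{1/3}n$, and none is discarded unless $|T_\alpha|>\eta^{1/3}n$. Hence

$$|T_\alpha'|\ge(1-2\eta^{1/3})|T_\alpha|. \tag{11}$$

Define bounded weights by

$$\omega_l(\alpha)=\frac{n}{|T_\alpha'|}\mathbf 1\{l\in T_\alpha'\},\qquad\omega_l(\emptyset)=0,\qquad\omega=\omega_L(\alpha^\circ).$$

**Lemma 9.** *We have $\mathbb Q(\omega>0,\ \gamma>\bar\gamma)\to0$.*

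*Proof.* Work on the event $\{\omega>0\}$, and write $\alpha^\circ=(i^\circ,j^\circ)$. Note that $i^\circ\ne L$. The players $j$ for which $(L,j)$ is not a test contribute at most $\lambda b^2\zeta$ to $\gamma$.

Now let $(L,j)$ be a test. For each value $(l,t,\beta)$ of $(L,\tau^\circ,\alpha^\circ)$, the vector $u_j$ is a fixed function of $(\mathcal F_t^j,y',y^\beta)$. It uses $y^\beta$ only if $j=j^\circ$. Apply Lemma 6(b) with a union bound over these polynomially many values, and then Lemma 7(c,d). W.h.p. under $\mathbb P$, and hence under $\mathbb Q$,

$$|x-u_j|_{N_j}^2\ge(\rho-\theta)|N_j|-b^2|T_{\alpha^\circ}|\,\mathbf 1\{j=j^\circ\}-o(n).$$

By Lemma 8 and the law of large numbers, the left side is $\rho|N_j|-|u_j|_{N_j}^2+o(n)$. Therefore

$$|u_j|_{N_j}^2\le\theta|N_j|+b^2|T_{\alpha^\circ}|\,\mathbf 1\{j=j^\circ\}+o(n).$$

We also always have $|u_j|_{N_j}^2\le b^2|N_j|$. Since $L\in T'_{\alpha^\circ}$, one of $|T_{\alpha^\circ}|$ and $|N_{j^\circ}|$ is at most $\eta^{1/3}n$. Summing over $j$ gives $\gamma\le\lambda\theta+\lambda b^2(\zeta+\eta^{1/3})+o(1)$, which is eventually less than $\bar\gamma$. ∎

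### C. The cavity field

The likelihood ratio $R_a$ involves the true signal. We now show that each player's part of it can be computed with that player's estimate instead.

**Lemma 10.** *Fix $a\in\mathbb R$. For each $j$, let $\psi_j$ be a uniformly bounded function of $(\mathcal V_j,g_j)$, and put $\psi=\prod_j\psi_j$. Then*

$$\mathbb E_{\mathbb Q}[\omega\psi R_a]=\mathbb E_{\mathbb Q}\big[\omega\psi\,e^{ah-a^2\gamma/2}\big]+o(1).$$

*Moreover, $h$ has bounded exponential moments of every order.*

*Proof.* Put $\xi_j=n^{-1/2}\sum_{r\in N_j}S_{Lr}x_r$. By (6), $\xi_j$ has bounded exponential moments. By (CI), $h_j=\mathbb E_{\mathbb Q}[\xi_j\mid\mathcal V_j,g_j]$, so Jensen's inequality gives the same for $h_j$, and hence for $h$. Every factor below thus has bounded moments of all orders, and errors that vanish in probability may be discarded.

Expand the logarithm in (8), and use the law of large numbers and $\langle u_j,w_j\rangle=o(n)$. This gives, in probability,

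$$R_a=\prod_je^{ah_j-a^2\gamma_j/2}(1+D_j)+o(1),\qquad D_j=\exp\Big(\frac{a\langle\tilde S(g_j),w_j\rangle}{\sqrt n}-\frac{a^2\lambda|w_j|^2}{2n}\Big)-1.$$

We remove the factors $1+D_j$ one at a time. Each step changes the expectation by a term $\mathbb E[\phi\chi D_j]$. Here $\phi$ is a function of $(\mathcal C,g_{-j})$, $\chi$ is a function of $(\mathcal V_j,g_j)$, and both have bounded moments.

Let $D_j'$ be $D_j$ with $g_j'$ in place of $g_j$. By Lemma 8, $D_j-D_j'\to0$ in probability, so it suffices to bound $\mathbb E[\phi\chi D_j']$.

Given $\mathcal V_j$, the pair $(g_j,g_j')$ is independent of $(\mathcal C,g_{-j})$. Let tildes refer to a second, conditionally independent copy of $(\mathcal C,g_{-j})$, with the same $g_j'$. Cauchy–Schwarz gives

$$|\mathbb E[\phi\chi D_j']|^2\le\mathbb E[\chi^2]\;\mathbb E\big[\phi\tilde\phi\,D_j'\tilde D_j'\big].$$

Given the view and both copies, $g_j'$ has law $\tilde P^\otimes$. By (6), the average of $D_j'\tilde D_j'$ over $g_j'$ is

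$$\exp\big(a^2\lambda\langle w_j,\tilde w_j\rangle/n\big)-1+o(1).$$

This is bounded, and tends to zero in probability by Lemma 8. ∎

The field $h$ is not a sum of independent terms, since $u_j$ depends on row $L$ through the board. We identify its law from its Laplace transform. The next lemma, proved in Appendix C, says that the monitor's outcome does not bias a typical row.

**Lemma 11.** *For every fixed $a\in\mathbb R$, we have $\mathbb E_{\mathbb Q}[\omega R_a]\to p_*$.*

Let $Z$ be a new standard Gaussian, and put $\bar h=h+\sqrt{(\bar\gamma-\gamma)_+}\,Z$. When $\gamma\le\bar\gamma$, averaging $e^{a\bar h-a^2\bar\gamma/2}$ over $Z$ gives $e^{ah-a^2\gamma/2}$. Lemmas 9 and 10 therefore yield

$$\mathbb E_{\mathbb Q}[\omega\psi R_a]=\mathbb E_{\mathbb Q}\big[\omega\psi\,e^{a\bar h-a^2\bar\gamma/2}\big]+o(1). \tag{12}$$

Take $\psi=1$ and apply Lemma 11. The case $a=0$ gives $\mathbb E_{\mathbb Q}\,\omega\to p_*$. Under the probability measure proportional to $\omega\,\mathbb Q$, the Laplace transform of $\bar h$ then converges to $e^{a^2\bar\gamma/2}$ for every real $a$. Under that measure, consequently,

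$$\bar h\ \Rightarrow\ \mathcal N(0,\bar\gamma). \tag{13}$$

### D. The proof

We bound the error of the estimator that triggered the stop in two ways. Average over $L$, and use Lemma 7(b,d) and (11). This gives

$$\mathbb E_{\mathbb P}\big[\omega\,(x_L-v_L^{\tau^\circ,\alpha^\circ})^2\big]\le\frac{\rho-\theta}{1-2\eta^{1/3}}\,p_*+o(1). \tag{14}$$

Let $\hat v$ be defined like $v_L^{\tau^\circ,\alpha^\circ}$, but without conditioning on the coordinate $y_L^{\alpha^\circ}$. That coordinate tilts the posterior by $\exp(x_L'y_L^{\alpha^\circ}(s)-sx_L'^2/2)$. It therefore moves the posterior mean of $x_L$ by at most $C(|y_L^{\alpha^\circ}(s)|+s)$, where $C$ depends only on $b$.

The Brownian motions $Z_L^\alpha$ are independent of the cavity monitor's outcome, and $\mathbb E_{\mathbb P}\,\omega\to p_*$. So for a constant $C_1$ depending only on $p$,

$$\mathbb E_{\mathbb P}\big[\omega\,(x_L-\hat v)^2\big]\le\Big(\frac{\rho-\theta}{1-2\eta^{1/3}}+C_1\sqrt\varepsilon\Big)p_*+o(1). \tag{15}$$

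For the lower bound, note that $\hat v$ is a function of $(\mathcal V_{j^\circ},g_{j^\circ})$, and that every view contains $j^\circ$. So (12) applies with $\psi=(a-\hat v)^2$. By (8) and (CI),

$$\mathbb E_{\mathbb P}\big[\omega(x_L-\hat v)^2\big]=\sum_ap(a)\,\mathbb E_{\mathbb Q}\big[\omega R_a(a-\hat v)^2\big]\ge\mathbb E_{\mathbb Q}\big[\omega\,G(\bar h)\big]-o(1),$$

where

$$G(u)=\min_{c\in\mathbb R}\sum_ap(a)\,e^{au-a^2\bar\gamma/2}(a-c)^2.$$

The function $G$ is continuous and non-negative. Its mean under $\mathcal N(0,\bar\gamma)$ is the minimum mean squared error of the scalar Gaussian channel, namely $\rho-\Psi(\bar\gamma)$. By (13) and Fatou's lemma,

$$\liminf\ \mathbb E_{\mathbb P}\big[\omega(x_L-\hat v)^2\big]\ge\big(\rho-\Psi(\bar\gamma)\big)\,p_*. \tag{16}$$

Since $p_*>0$, inequalities (15) and (16) contradict (5). This proves Theorem 1. ∎

## Appendix

### A. The board reveals little about a typical row

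We prove Lemma 5. Let $\Pi$ be the final board. All mutual informations below are under $\mathbb P$ and conditional on $x$, so the entries are independent. For independent inputs, conditioning on more of the other inputs can only increase the information that $\Pi$ carries about a given one.

Let $Y^{(s)}$ retain each entry of $Y$ independently with probability $s$, and erase it otherwise. Then

$$\frac d{ds}I(\Pi;Y^{(s)})=\sum_eI(\Pi;Y_e\mid Y^{(s)}_{-e}).$$

The right side is non-decreasing in $s$, and its integral over $[0,1]$ is at most $B$. At $s=1-\delta/2$ it is therefore at most $2B/\delta$.

Given $x$ and $Y_e$, the entry $\tilde Y_e$ is blank with probability $\delta/(1+W_eS_n(Y_e))\ge\delta/2$. Thus $\tilde Y$ is an entrywise degradation of $Y^{(1-\delta/2)}$, and

$$\sum_eI(\Pi;\tilde Y_e\mid\tilde Y_{-e})\le2B/\delta.$$

Write $\tilde Y_l$ for row $l$ and $\tilde Y_{-l}$ for the other entries. Each entry lies in two rows, so the chain rule gives

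$$\frac1n\sum_lI(\Pi;\tilde Y_l\mid\tilde Y_{-l})\le\frac{4B}{\delta n}=o(n).$$

The negative part of an information density has mean at most one. By Markov's inequality, w.h.p.

$$\log\frac{\mathbb P(\Pi\mid\tilde Y)}{\mathbb P(\Pi\mid L,x,\tilde Y_{-L})}\le o(n).$$

By (8), replacing the denominator by $\mathbb Q(\Pi\mid L,\tilde Y_{-L})$ changes the logarithm by $O(n^{3/4})$. The resulting ratio is $(d\nu/d\tilde P^\otimes)(\tilde Y_L)$. It is at most $e^{o(n)}$ w.h.p. under $\mathbb P$, hence also under $\mathbb Q$.

Thus, w.h.p. under $\mathbb Q$, the law $\nu$ is within total variation $o(1)$ of a law $\nu'$ with relative entropy $D(\nu'\|\tilde P^\otimes)=o(n)$. Marton's inequality [18] states that

$$\bar d(\nu',\tilde P^\otimes)\le\sqrt{nD(\nu'\|\tilde P^\otimes)/2}.$$

Since $\bar d\le n$ always, the lemma follows. ∎

### B. Properties of the loss

We prove Lemma 6.

(a) Fix $t$ and $\alpha=(i,j)$, and put $v_s=\mathbb E[x\mid\mathcal F_t^j,y^\alpha(s)]$. Itô's formula gives

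$$\log\frac{\Lambda_\alpha(x)}{\mu_t^j(\Lambda_\alpha)}=\frac12\int_0^\varepsilon|x-v_s|_{T_\alpha}^2\,ds+\int_0^\varepsilon\sum_{r\in T_\alpha}(x_r-v_{s,r})\,dZ_r^\alpha(s).$$

The martingale has quadratic variation $O(n)$. Its absolute value is thus at most $n^{3/4}$ with probability $1-O(e^{-c\sqrt n})$. Jensen's inequality and a union bound finish the proof.

(b) Let $\mathbb P'$ be the law under which $y'$ and $y^\beta$ are pure noise, and put $J=d\mathbb P/d\mathbb P'$. Under $\mathbb P'$ and given $(\mathcal F_t^j,y',y^\beta)$, the vector $u$ is fixed, and $y^\alpha$ has density $\mu_t^j(\Lambda_\alpha)$ with respect to Wiener measure. Hence

$$\mathbb E_{\mathbb P}\Big[\frac{\Lambda_\alpha(u)}{J\,\mu_t^j(\Lambda_\alpha)}\Big]=\mathbb E_{\mathbb P'}\Big[\frac{\Lambda_\alpha(u)}{\mu_t^j(\Lambda_\alpha)}\Big]=1.$$

By Markov's inequality, except with probability $e^{-n^{3/4}}$,

$$\frac\varepsilon2K_t^\alpha\le\log\frac{\Lambda_\alpha(x)}{\Lambda_\alpha(u)}+\log J+n^{3/4}.$$

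The first term equals $\frac\varepsilon2|x-u|_{T_\alpha}^2$, and the second equals $\frac\sigma2|x|^2+\frac\varepsilon2|x|_{T_\beta}^2$, each up to a conditionally centred Gaussian of variance $O(n)$. The claim follows because $\sigma=o(1)$. If $u$ does not use $y^\beta$, leave that channel unchanged in $\mathbb P'$.

(c) The loss $K_0^\alpha$ is a sum of $|T_\alpha|$ i.i.d. terms with finite exponential moments and mean $2i_0(\varepsilon)/\varepsilon$. The first claim follows from (5) and a union bound.

For $t<n$, formula (9) gives $\mu_{t+1}^j\le e^{O(n^{3/4})}\mu_t^j$. For $t\ge n$, Bayes' rule gives $\mu_{t+1}^j\le\mu_t^j/\kappa$, where $\kappa$ is the probability, given $\mathcal F_t^j$, of the bit actually written. We have $\mathbb P(\kappa<n^{-4})\le2n^{-4}$. A union bound over $t$ and $j$ proves the second claim. ∎

### C. The monitor does not bias a typical row

We prove Lemma 11. Put

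$$U_l=\prod_{r\ne l}\frac{1+a\,x_rS_{lr}/\sqrt n}{1+x_lx_rS_{lr}/\sqrt n},\qquad F_\alpha=\frac1n\sum_l\omega_l(\alpha)U_l.$$

The $U_l$ have bounded moments of all orders, and $\mathbb E_{\mathbb P}[U_l\mid x]=1$. Thus $\mathbb E_{\mathbb P}[F_\alpha\mid x]=1$ for every test $\alpha$. By (8) and Lemma 7(d),

$$\mathbb E_{\mathbb Q}[\omega R_a]=\mathbb E_{\mathbb P}[\omega U_L]=\mathbb E_{\mathbb P}[\mathbf 1_AF_{\alpha^*}]+o(1).$$

Condition on $x$, and resample one entry $e=\{l,r\}$, with new score $S_e'$. This changes $F_\alpha$ by at most

$$Cn^{-3/2}(U_l+U_r)(|S_e|+|S_e'|).$$

Up to a bounded factor, $U_l$ and $U_r$ may be replaced by the products with entry $e$ omitted, which are independent of $S_e$ and $S_e'$. The change is therefore $O(n^{-3/2})$ in $L^4$.

Burkholder's inequality, applied to the martingale that reveals the entries one at a time, gives

$$\|F_\alpha-1\|_4^2\le Cn^2\cdot n^{-3}=C/n.$$

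There are at most $kn$ tests, so $\mathbb E\max_\alpha|F_\alpha-1|^4=O(1/n)$. Hence $\mathbb E_{\mathbb P}[\mathbf 1_AF_{\alpha^*}]=\mathbb P(A)+o(1)$. ∎

### D. The corollaries

*Corollary 2.* Choose $m'\in(m_{\rm Algo},m)$, take $\eta$ from Theorem 1 for $m'$, and fix a small $\epsilon>0$. We may assume that $\hat M$ is symmetric and that $\|\hat M\|_F\le3\rho n$, since a larger norm gives error above $\rho^2n^2$ w.h.p.

The eigenvectors of $\hat M$ with eigenvalue above $\epsilon n$ span a space $V$ of bounded dimension. Apply Theorem 1 to each vector in a finite net of the unit sphere of $V$. W.h.p., the projection $x_V$ satisfies $|x_V|^2\le(m'+\epsilon)n$. Expanding in the eigenbasis gives

$$\|xx^T-\hat M\|_F^2\ge|x|^4-|x_V|^4-2\epsilon n|x|^2.$$

For small $\epsilon$, this exceeds $(\rho^2-m^2)n^2$ w.h.p.

*Corollary 3.* Cut the stream into a constant number of consecutive pieces of at most $\eta n^2$ entries, one for each player. Each player runs the algorithm on that piece and writes the memory on the board. This costs $O(PM)$ bits.

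*Corollary 4.* Divide the entries among a constant number of players. For each query, every player writes a partial sum rounded to a multiple of $n^{-3}$, using $O(\log n)$ bits. The Gaussian noise comes from the public coins. Rounding changes the law of each answer by $O(n^{-3})$ in total variation, so the law of the whole run changes by $o(1)$. ∎
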